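\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\con}{\mathbin{\lrcorner}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\divi}{div}

\title{Kuznetsov's Fano threefold conjecture via theta divisors}
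\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth quartic double solid and a smooth Gushel--Mukai threefold never have isomorphic principally polarized intermediate Jacobians. Consequently they are never birational, and the Kuznetsov component of either one has no Fourier--Mukai embedding into the derived category of any smooth birational model of the other. The proof compares the tangent cones at the double points of the two theta divisors.
\end{abstract}

\maketitle

\section{Introduction}
We work over $\CC$. Let $Y=\{w^2=f\}\subset\PP(1,1,1,1,2)$ be a smooth quartic double solid and let $X$ be a smooth Gushel--Mukai threefold. Their Kuznetsov components are defined by
$$D^b(Y)=\langle\Ku(Y),\oh_Y,\oh_Y(1)\rangle,\qquad D^b(X)=\langle\Ku(X),\oh_X,\mathcal U_X^\vee\rangle,$$
where $\mathcal U_X$ is the tautological bundle. Each component determines the intermediate Jacobian \cite{Per22}, which in both cases is a principally polarized abelian variety of dimension $10$. We first recall how the two families have been compared.

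\subsection{Kuznetsov's Fano threefold conjecture}
In degree two, \cite[Conjecture 3.7]{Kuz09} predicted equivalences $\Ku(Y)\simeq\Ku(X)$ along a correspondence dominating both moduli spaces. Zhang \cite{Zha20}, using Bridgeland moduli spaces, and Bayer--Perry \cite{BP23}, using K3 categories, showed that there is no such equivalence for any pair. Lin and Zhang \cite{LZ23} found a third proof through the Hochschild--Serre algebra. Their main theorem says that
$$\gamma_Y\colon\HH^2(\Ku(Y))\to\Hom(\HH_{-1}(\Ku(Y)),\HH_1(\Ku(Y)))$$
has a one dimensional kernel. Thus $\gamma_Y$ has rank $19$, whereas $\gamma_X$ is injective \cite{JLLZ22} and has rank $20$.

\subsection{Intermediate Jacobians and Tyurin's conjecture}
Much earlier, Tyurin \cite{Tyu80} conjectured that a general $X$ is birational to some $Y$. Debarre, Iliev and Manivel \cite{DIM12} disproved this: the varieties $J(X)$ depend on $20$ parameters and the varieties $J(Y)$ on $19$. This count says nothing about special $X$. The categorical theorems do not settle the special cases either, because an isomorphism of Jacobians is not known to come from an equivalence. Moreover, every $J(Y)$ is a limit of varieties $J(X)$ by Kuznetsov--Shinder \cite{KS23}, so the locus of the $J(Y)$ is a divisor in the closure of the locus of the $J(X)$. The question is whether the two loci meet.

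\subsection{Singularities of the theta divisor}
Building on work of Welters \cite{Wel81}, Tikhomirov \cite{Tik86} parametrized the theta divisor of a general $J(Y)$ by sextic curves of genus $3$. Voisin \cite{Voi88} found a five dimensional component of its singular locus; see also \cite{Deb90}. For general $X$, it is conjectured in \cite[Conjecture 8.1]{DIM11} that the singular locus of the theta divisor has dimension four, with a unique component of that dimension, which is a sum of two surfaces.

\subsection{Main Results}
We show that the intermediate Jacobian alone separates the two families, with no genericity assumption.

\begin{thm}\label{main}
Let $Y$ be any smooth quartic double solid and let $X$ be any smooth Gushel--Mukai variety of dimension $3$ or $5$. Then $J(X)$ and $J(Y)$ are not isomorphic as principally polarized abelian varieties.
\end{thm}

\begin{cor}\label{maincor}
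Let $Y$ be a smooth quartic double solid and $X$ a smooth Gushel--Mukai threefold.
\begin{enumerate}
\item $X$ and $Y$ are not birational.
\item Let $X'$ and $Y'$ be smooth projective threefolds birational to $X$ and $Y$ respectively. There is no fully faithful functor of Fourier--Mukai type $\Ku(X)\to D^b(Y')$ or $\Ku(Y)\to D^b(X')$.
\end{enumerate}
\end{cor}

Part (2) contains the non-equivalence theorem recalled above. The proof of Theorem~\ref{main} rests on two statements about double points. To $X$ is attached a Lagrangian subspace $A\subset\wedge^3V$ without decomposable vectors, where $V$ is a six dimensional space with a volume form \cite{DK18}. It defines two surfaces $\Sigma\subset\PP(V)$ and $\Sigma'\subset\PP(V^\vee)$, with double covers $F$ and $F'$. For $v\in V$ and $\phi\in V^\vee$, consider the quadratic form
$$Q_{v,\phi}(\xi)=\xi\wedge v\wedge(\phi\con\xi),\qquad \xi\in A.$$

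\begin{thm}\label{GM}
Let $X$ be a smooth Gushel--Mukai variety of dimension $3$ or $5$, with theta divisor $\Theta$. There are an identification $T_0J(X)=A$ and a nonconstant morphism $\sigma\colon F\times F'\to\Theta$ with the following property. For general $(x,y)\in F\times F'$, lying over $([v],[\phi])$, the point $\sigma(x,y)$ is a double point of $\Theta$ whose tangent cone is the rank $6$ quadric $Q_{v,\phi}$.
\end{thm}

Write $R=\CC[x_0,\dots,x_3]$ and let $\Jac(f)$ be the Jacobian ring of $f$. Then $T_0^\vee J(Y)=R_2$, and multiplication gives a map $\Sym^2R_2\to\Jac(f)_4$, $h\mapsto\bar h$.

\begin{thm}\label{QDS}
Let $Y$ be a smooth quartic double solid and $\Theta\subset J(Y)$ a symmetric theta divisor. Let $z\in\Theta$ be a double point with $2z\neq0$, whose tangent cone $h\in\Sym^2R_2$ has rank at least $3$. Then $q\bar h=0$ in $\Jac(f)_6$ for every $q$ in the image of $h\colon R_2^\vee\to R_2$.
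\end{thm}

If $J(X)\cong J(Y)$, these theorems produce an isomorphism between two algebras with Hilbert functions $(1,10,20,10,1)$ and $(1,10,19,10,1)$. The final contradiction is therefore between the same two numbers as in \cite{LZ23}, now obtained from a single theta divisor.

\subsection{Organization of the paper}
Section~\ref{sec:EPW} collects what we need on $F$ and $F'$. Theorem~\ref{GM} is proved in Section~\ref{sec:GM} and Theorem~\ref{QDS} in Section~\ref{sec:QDS}. Section~\ref{sec:main} deduces Theorem~\ref{main} and Corollary~\ref{maincor}.

\section{Double EPW surfaces}\label{sec:EPW}
For nonzero $v\in V$ and $\phi\in V^\vee$ put
$$K_v=A\cap(v\wedge\wedge^2V),\qquad K_\phi=A\cap\wedge^3\ker\phi .$$
The following facts are due to O'Grady and Debarre--Kuznetsov; see \cite[\S2.2]{DK20}. The locus $Z=\{K_v\ne0\}\subset\PP(V)$ is a sextic hypersurface. The determinantal scheme $\Sigma=\{\dim K_v\geq2\}$ is a normal integral surface of degree $40$. On its smooth locus $\Sigma_\sm$ the spaces $K_v$ form a rank two bundle $\cK$. There is an integral double cover $\pi\colon F\to\Sigma$, \'etale over $\Sigma_\sm$ and with a node over each singular point, such that
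$$\pi_*\oh_F=\oh_\Sigma\oplus\omega_\Sigma(-3).$$
Let $\iota$ be its involution and $H$ the hyperplane class. Then $\omega_F=\oh_F(3H)$ and $H^2=80$.

The volume form identifies $A$ with $A^\perp\subset\wedge^3V^\vee$. The same construction for $A^\perp$ gives $\Sigma'=\{\dim K_\phi\ge2\}$, together with $\cK'$, $F'$, $\iota'$ and $H'$. Points $x\in F$ and $y\in F'$ will always lie over $[v]$ and $[\phi]$. We write $\equiv$ for numerical equivalence.

\begin{thm}[Debarre--Kuznetsov]\label{DK}
The group $H_1(F,\mathbb Z)$ is free of rank $20$, and $J(X)\cong\operatorname{Alb}(F)$. Let $\alpha\colon F\to J(X)$ be an Albanese map and $\theta$ the class of the principal polarization. Then
\begin{enumerate}
\item $\alpha^*\theta\equiv\frac32H$ and $\alpha_*[H]=12\,\theta^9/9!$;
\item the image of $\wedge^2H^1(\oh_F)\to H^2(\oh_F)$ is the $\iota$-invariant part $H^2(\oh_\Sigma)$.
\end{enumerate}
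\end{thm}

\begin{proof}
The first sentence is \cite[Theorem 1.1]{DK20}. For smooth $F$, the formula for $\alpha^*\theta$ and statement (2) are in \cite[Remark 1.2]{DK20}. For very general $A$ the Picard number of $J(X)$ is one \cite[Corollary 5.3]{DIM12}. By hard Lefschetz, $\alpha_*[H]$ is then a multiple of $\theta^9$, and $\alpha^*\theta\cdot H=120$ fixes the multiple. These statements pass to every $A$ by simultaneous resolution of the nodes. For (2), note that $h^2(\oh_\Sigma)$ is constant, as is the rank of a morphism of variations of Hodge structure on the $(0,2)$-parts.
\end{proof}

The cohomology groups below also appear in \cite[Corollary B.5]{DK19}. We give a proof because we need the multiplication, for every $A$.

\begin{lem}\label{coh}\leavevmode
\begin{enumerate}
\item $H^0(F,kH)=\Sym^kV^\vee$ for $k=1,2$, and $H^1(\oh_\Sigma)=H^1(\oh_\Sigma(1))=0$.
\item $H^1(\oh_F)=A$ and $H^1(F,H)=\wedge^2V$. Multiplication by $\psi\in V^\vee$ is the contraction $\xi\mapsto\psi\con\xi$.
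\item $\omega_\Sigma=\det\cK^\vee$ on $\Sigma_\sm$, and $\wedge^2A^\vee\to H^0(\omega_\Sigma)$ is bijective. In particular the spaces $K_v$, $[v]\in\Sigma_\sm$, span $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cQ$ be the quotient bundle on $\PP(V)$, and let $\cF=\wedge^2\cQ\otimes\oh(-1)$ be the bundle with fibres $v\wedge\wedge^2V$. It has $\det\cF=\oh(-6)$. The map $\cF\to A^\vee\otimes\oh$ is locally a symmetric matrix, with corank two locus $\Sigma$ of the expected codimension. Consider its exterior square
$$\cG=[\Sym^2\cF\to\cF\otimes A^\vee\to\wedge^2A^\vee\otimes\oh],$$
in degrees $-2,-1,0$. For such a matrix $S$, the dual of J\'ozefiak's resolution \cite{Joz78} is the exact sequence
$$0\to\oh\xrightarrow{\operatorname{adj}S}\mathrm{Sym}_{10}\xrightarrow{\ \cdot S\ }\mathrm{Mat}_{10}/\oh\cdot\mathrm{Id}\xrightarrow{\ S\cdot\ }\mathrm{Mat}_{10}/\mathrm{Sym}_{10}\to\omega_\Sigma\to0 .$$
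Hence $\cH^{-2}(\cG)=0$, and $\cH^{-1}(\cG)$ is locally $\oh/(\det S)$, generated by $\mathrm{Id}$. By Grothendieck--Lefschetz it is $\oh_Z(j)$ for some $j$. The sheaf $\cH^0(\cG)$ is locally isomorphic to $\omega_\Sigma$ and restricts to $\det\cK^\vee$ on $\Sigma_\sm$. There the normal bundle is $\Sym^2\cK^\vee$, and the sequence $0\to\cK\to\cF\to A^\vee\otimes\oh\to\cK^\vee\to0$ gives $(\det\cK^\vee)^2=\oh(6)$. So $\det\cK^\vee=\omega_\Sigma$ and $\cH^0(\cG)=\omega_\Sigma$.

By Bott's theorem, the only nonzero cohomology groups of $\oh(-k)$, $\cF(-k)$ and $(\Sym^2\cF)(-k)$ for $0\le k\le3$ are
\begin{gather*}
H^0(\oh)=H^1(\Sym^2\cF)=H^3(\cF(-3))=\CC,\\
H^3((\Sym^2\cF)(-2))=\wedge^2V,\qquad H^3((\Sym^2\cF)(-3))=\wedge^3V .
\end{gather*}
Line bundles on $Z$ have no cohomology in degrees $1,2,3$. Therefore $H^i(\omega_\Sigma(-k))=\mathbb H^i(\cG(-k))$ for $i=0,1$, and
$$H^2(\omega_\Sigma(-k))=H^4(\oh_Z(j-k))\qquad(0\le k\le2),$$
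compatibly with multiplication by $V^\vee$. Taking $k=0$ gives $j=0$, and Serre duality gives (1). Since $\mathbb H^{-1}(\cG)=H^0(\oh_Z)\neq0$, the differential $H^1(\Sym^2\cF)\to\wedge^2A^\vee$ vanishes. This gives (3).

Finally, $H^1(F,H)=\mathbb H^1(\cG(-2))=\wedge^2V$, and $H^1(\oh_F)$ is the kernel of a map $\wedge^3V\to A^\vee$. This map is an $\mathrm{SL}(V)$-equivariant endomorphism of $\wedge^3V$ followed by the projection. It is nonzero because $h^1(\oh_F)=10$, so its kernel is $A$. The multiplication is induced by an equivariant map $V^\vee\otimes\wedge^3V\to\wedge^2V$. This map is surjective by the Euler sequence, since $H^4(\cQ^\vee\otimes\mathbb S_{2,2}\cQ\otimes\oh(-5))=0$ by Bott's theorem. It is thus the contraction, after rescaling.
\end{proof}

Let $[\phi]\in\Sigma'_\sm$ and $V_5=\ker\phi$. Then $K_\phi\subset\wedge^3V_5\cong\wedge^2V_5^\vee$ is a pencil of skew forms, all of rank $4$. Such pencils form one orbit (see \cite[\S3.2]{DIM12}), represented by
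\begin{equation}\label{normal}
t_0\wedge t_3+t_1\wedge t_4,\qquad t_1\wedge t_3+t_2\wedge t_4 .
\end{equation}
Taking kernels maps $\PP(K_\phi)$ isomorphically onto the conic
$$c_\phi=\{t_3=t_4=t_0t_2-t_1^2=0\},$$
and $K_v\cap K_\phi\neq0$ exactly when $[v]\in c_\phi$. From \eqref{normal} one also finds that $V^\vee\con K_\phi\subset\wedge^2V_5$ has dimension $9$. The space $W_\phi=\phi\con A\subset\wedge^2V_5$ is the annihilator of $K_\phi$ and has dimension $8$.

\begin{lem}\label{quadrics}\leavevmode
\begin{enumerate}
\item If $\phi(v)\ne0$, the kernel of $Q_{v,\phi}$ is $K_v\oplus K_\phi$. In particular $Q_{v,\phi}$ is nondegenerate for general $(v,\phi)\in V\times V^\vee$.
\item If $[\phi]\in\Sigma'_\sm$ and $\phi(v)=0$, then $Q_{v,\phi}$ is the pullback of the Pl\"ucker form under $\rho\colon A\to\wedge^2(V_5/v)$, $\xi\mapsto\phi\con\xi$. As $(v,\phi)$ varies, the maximal minors of $\rho$ cut out the conic bundle $\bigcup_\phi c_\phi$ scheme-theoretically.
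\item For general $[\phi]\in\Sigma'$ we have $c_\phi\not\subset\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $g\xi=v\wedge(\phi\con\xi)$. The bilinear form $\xi\wedge g\xi'$ is symmetric on $A$, so its kernel is $\{\xi\in A: g\xi\in A\}$. Now $g/\phi(v)$ is the projector onto $v\wedge\wedge^2V$ along $\wedge^3\ker\phi$.

(2) With $\eta=\phi\con\xi$, the form is $v\wedge\eta\wedge\eta\in\wedge^5V_5$. The cokernel of $\rho$ is $\wedge^2V_5/(W_\phi+v\wedge V_5)$. The normal form \eqref{normal} holds \'etale locally on $\Sigma'_\sm$, and presents this cokernel by
$$\begin{pmatrix}-t_3&-t_4&0&t_0&t_1\\0&-t_3&-t_4&t_1&t_2\end{pmatrix}.$$
Its $2\times2$ minors span the quadrics $t_3t_i$, $t_4t_i$ and $t_0t_2-t_1^2$.

(3) The surface $\Sigma$ has quotient singularities and $p_g>0$, so it is not uniruled. If it contained every $c_\phi$, these conics would all coincide. Then every $[\phi]\in\Sigma'$ would vanish at a fixed point, contrary to Lemma~\ref{coh}(1) for $F'$.
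\end{proof}

Debarre and Kuznetsov \cite{DK20} observed that $\pi$ splits over the curves $\Sigma\cap\{\phi=0\}$. We need this splitting in families.

\begin{prop}\label{E}
The divisor $I=\{\phi(v)=0\}\subset F\times F'$ equals $\bE+\iota\bE$ for an effective Cartier divisor $\bE$ with $\iota\bE=\iota'\bE$. The divisors $\bE$ and $\iota\bE$ have no common component. Over $\Sigma_\sm\times\Sigma'_\sm$, the scheme $\bE\cap\iota\bE$ lies in the preimage of $\bigcup_\phi c_\phi$.
\end{prop}

\begin{proof}
Let $U\subset F_\sm\times F'_\sm$ be the open set where $K_v\cap K_\phi=0$. By Lemma~\ref{quadrics}, its complement in $F\times F'$ has codimension at least two, and on $U$ the form $Q_{v,\phi}$ has rank $6$ and kernel $K_v\oplus K_\phi$.

By Lemma~\ref{coh}(3), there is an isomorphism $\det\cK\cong\oh(-3H)$ on $F_\sm$ that changes sign under $\iota$, and similarly on $F'_\sm$. So $\det\cK\otimes\det\cK'\to\wedge^4A$ defines a section $\kappa$ of $\wedge^4A\otimes\oh(3H+3H')$, odd under both involutions and nowhere zero on $U$. Identify $\wedge^4A=\wedge^6A^\vee$. Then $\wedge^6Q_{v,\phi}$ is $\kappa\otimes\kappa$ times a unit on $U$, and such a unit is constant.

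On $I$, the maximal minors of $\rho$ give a section $\kappa'$ of the same bundle, even under both involutions. By Lemma~\ref{quadrics}(2), $\wedge^6Q_{v,\phi}$ is a nonzero constant times $\kappa'\otimes\kappa'$. After rescaling we obtain $\kappa=\varepsilon\kappa'$ on $I\cap U$, with $\varepsilon=\pm1$ locally constant. Let $\bE$ be the closure of the part where $\varepsilon=1$. Both involutions exchange the two parts.

The singularities of $F\times F'$ are products of quotients $\CC^2/\pm1$ and smooth germs. A local equation of $\bE$ on the smooth cover is semi-invariant. It is invariant because $I$ contains no fibre $\{x\}\times F'$ or $F\times\{y\}$. So $\bE$ is Cartier. It has no embedded points, so over $\Sigma_\sm\times\Sigma'_\sm$ we have $\kappa=\kappa'$ on $\bE$ and $\kappa=-\kappa'$ on $\iota\bE$. Hence $\kappa'=0$ on their intersection.
\end{proof}

Put $E_y=\bE|_{F\times\{y\}}$. Since $\iota E_y=E_{\iota'y}$ and $F'$ is connected, $E_y\equiv\frac12H$. Likewise $\bE|_{\{x\}\times F'}\equiv\frac12H'$.

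\section{Theta divisors of Gushel--Mukai varieties}\label{sec:GM}
Let $\vartheta$ be a theta function defining $\Theta\subset J(X)$. For $z\in J(X)$, let $L_z$ be the pullback of $\oh(\Theta)$ under $x\mapsto\alpha(x)+z$. By Theorem~\ref{DK}, the map $z\mapsto L_z$ identifies $J(X)$ with the variety of all line bundles on $F$ of numerical class $\frac32H$. Its differential identifies $T_0J(X)$ with $H^1(\oh_F)=A$. Define $\beta\colon F'\to J(X)$ and $\sigma$ by
$$L_{\beta(y)}=\oh_F(H+E_y),\qquad\sigma(x,y)=\alpha(x)+\beta(y).$$
By the seesaw theorem there is a line bundle $M$ on $F'$ with
$$\sigma^*\oh(\Theta)=\oh(\bE+H+H')\otimes M .$$
We use the standard obstruction to deforming sections: if a section $s$ extends to first order when its line bundle moves in the direction $\xi\in H^1(\oh_F)$, then $\xi\cup s=0$.

\begin{lem}\label{sections}
Let $y\in F'$ be general and let $e$ be the equation of $E_y$.
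\begin{enumerate}
\item $H^0(F,E_y)=\CC e$ and $H^0(F,H+E_y)=e\cdot V^\vee$.
\item $d\beta(T_yF')=K_\phi$.
\item Let $\Lambda\subset\wedge^2V$ be the kernel of $e\colon H^1(F,H)\to H^1(F,H+E_y)$. Then $\dim(\phi\con\Lambda)\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
The curves $E_y$ and $\iota E_y$ avoid the nodes and have no common component. We normalize $e\cdot\iota^*e=\phi$.

(1) Let $s\in H^0(kH+E_y)$ with $k=0,1$. By Lemma~\ref{coh}(1), the section $s\cdot\iota^*e$ is $\iota$-invariant. So $e$ divides it, and hence divides $s$.

(2) By (1), $\beta(y)$ determines $E_y$ and thus $[\phi]$, so $d\beta$ has rank two. If $\xi$ is in its image, then $\xi\cup e=0$. Multiplying by $\iota^*e$ gives $\phi\con\xi=0$, that is, $\xi\in K_\phi$.

(3) Since $E_y\cdot\iota E_y=20$, the scheme $E_y\cap\iota E_y$ is the preimage of a subscheme $N\subset\Sigma$ of length $10$. The invariant part of the Koszul complex of $(e,\iota^*e)$ is
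$$0\to\omega_\Sigma(-2)\xrightarrow{\ e\ }\pi_*\oh_F(H+E_y)\to\mathcal I_N(2)\to0,$$
where the last map is $s\mapsto s\,\iota^*e+e\,\iota^*s$. By Proposition~\ref{E}, $N\subset c_\phi$. So the quadrics through $N$ are those through $c_\phi$, and $h^0(\mathcal I_N(2))=16$. By Lemma~\ref{coh}, $H^0(\omega_\Sigma(-2))=0$ and $H^1(\omega_\Sigma(-2))=H^1(F,H)$. Hence $\dim\Lambda=16-6=10$. By the proof of (2), $\Lambda$ contains the nine dimensional space $V^\vee\con K_\phi$, which is killed by $\phi$.
\end{proof}

\begin{lem}\label{degree}
We have $M\cdot H'\le0$.
\end{lem}

\begin{proof}
Let $P\in H^1(F)\otimes H^1(F')$ be the mixed K\"unneth component of $\sigma^*\theta$. Then
$$\bE\equiv\tfrac12(H+H')+P,\quad\iota\bE\equiv\tfrac12(H+H')-P,\quad M\equiv\beta^*\theta-\tfrac32H'.$$
The square of the Poincar\'e class integrates to $-2m\theta$ over a curve of class $m\theta^9/9!$. With $m=12$ from Theorem~\ref{DK}, we get
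\begin{equation}\label{int}
\bE\cdot\iota\bE\cdot H\cdot H'=3200+24\,\beta^*\theta\cdot H'.
\end{equation}

Let $C'\in|H'|$ be general, and consider the conic bundle $\PP(\cK'|_{C'})\subset\PP(V)\times C'$ with tautological line bundle $\oh(-\zeta)\subset\cK'$. On this ruled surface $\zeta^2=240$, $\zeta\cdot H'=80$ and $H'^2=0$. The kernel of $\xi\in\wedge^2V_5^\vee\otimes\det V_5$ is spanned by its square in $V_5\otimes\det V_5$, so $H=2\zeta-H'$. The bundle $\oh(-\zeta)$ lies in both $\cF$ and $A\otimes\oh$. The determinant of
$$\cF/\oh(-\zeta)\to\big((A\otimes\oh)/\oh(-\zeta)\big)^\vee$$
belongs to the ideal of $\Sigma$, and is nonzero by Lemma~\ref{quadrics}(3). Its divisor $\Delta$ has class $6H-2\zeta$, so $\Delta\cdot H=3040$.

No component of the curve $\bE\cap\iota\bE\cap(F\times C')$ lies over a node of $F$. By Proposition~\ref{E}, this curve is generically a subscheme of the preimage of $\Delta$. So \eqref{int} is at most $6080$, which means $\beta^*\theta\cdot H'\le120$.
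\end{proof}

The next argument adapts Mumford's treatment of Prym theta divisors \cite{Mum74} to a surface. For the Fano surface of a quartic double solid, Welters \cite{Wel81} proved the related fact that a general translate of $\oh(\Theta)$ restricts to a bundle with one section.

\begin{lem}\label{contained}
The image of $\sigma$ lies in $\Theta$.
\end{lem}

\begin{proof}
Suppose not, and fix a general $y$. For general $y_1,y_2$ put $z=\beta(y)+\beta(y_1)-\beta(y_2)$. The theta function restricts to a nonzero section $s$ of $L_z$. There is also a section $s'$ with divisor $D=E_y+E_{y_1}+\iota E_{y_2}$, and $D$ has no component in common with $\iota D$.

Since $\iota$ acts by $-1$ on $\operatorname{Pic}^0(F)$, we have $L_z\otimes\iota^*L_z=\omega_F$. The section $s$ deforms in all directions, so $\xi\cup s=0$ for every $\xi\in H^1(\oh_F)$. By Theorem~\ref{DK}(2), the two-form $s\cdot\iota^*s'$ is orthogonal to the invariant part of $H^2(\oh_F)$. It is therefore anti-invariant, and
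$$\divi(s)+\iota D=\iota\divi(s)+D.$$
This forces $\divi(s)\geq D$, hence $\divi(s)=D$. Now let $y_2$ tend to $y_1$. The nonzero theta section of $L_{\beta(y)}$ then has divisor $E_y+E_{y_1}+\iota E_{y_1}$. This is absurd, because that divisor varies with $y_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{GM}]
Let $k\ge1$ be the multiplicity of $\Theta$ at a general point of the image of $\sigma$. The terms of degree $k$ in the Taylor expansion of $\vartheta$ form a nonzero element
$$\vartheta_k\in\Sym^kA^\vee\otimes H^0(\sigma^*\oh(\Theta)).$$

\emph{Step 1: restriction to $F\times\{y\}$, for general $y$.} By Lemma~\ref{sections}(1), $\vartheta_k(\xi)$ restricts to $e\,\psi(\xi)$, where $\psi\colon A\to V^\vee$ is polynomial of degree $k$. The sections $t^{-k}\vartheta(\alpha(x)+\beta(y)+t\xi)$ deform it in the direction $\xi$. Hence $\psi(\xi)\con\xi\in\Lambda$. Put $\eta=\phi\con\xi\in W_\phi$. By Lemma~\ref{sections}(3), there is a fixed nonzero $v_1\in V_5$ with $\psi(\xi)\con\eta\in\CC v_1$ for all $\xi$.

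Suppose this vector is nonzero for general $\xi$. Then $\psi(\xi)$ vanishes on $v_1$, and it is a nonzero element of the kernel of the image of $\eta$ in $\wedge^2(V_5/v_1)$. So the quadric $v_1\wedge\eta\wedge\eta$ vanishes on $W_\phi$. This is impossible: a quadric of rank $6$ on a ten dimensional space has no isotropic subspace of dimension $8$.

Thus $\psi(\xi)\con\eta=0$. A general $\eta\in W_\phi$ has rank $4$, and its kernel in $V_5^\vee$ is spanned by $v\mapsto v\wedge\eta\wedge\eta=Q_{v,\phi}(\xi)$. These five quadrics have no common factor, since $\Gr(2,V_5)$ contains no hypersurface of $\PP(W_\phi)=\PP^7$. Therefore
\begin{equation}\label{shape}
\psi(\xi)(v)=\lambda(\xi)\,Q_{v,\phi}(\xi)+\mu(\xi)\,\phi(v)\qquad(v\in V)
\end{equation}
for polynomials $\lambda,\mu$ of degrees $k-2$ and $k$, with $\lambda=0$ if $k=1$.

\emph{Step 2: $\lambda$ and $\mu$ do not depend on $y$.} Every component of $\bE$ dominates $F'$, so the equation of $\bE$ divides $\vartheta_k$. The quotient is a section of $\Sym^kA^\vee\otimes V^\vee\otimes M(H')$ on $F'$. The right side of \eqref{shape} embeds $(\Sym^{k-2}A^\vee\oplus\Sym^kA^\vee)\otimes M$ in this bundle, injectively at each point of $F'_\sm$. So $(\lambda,\mu)$ is a nonzero regular section of a direct sum of copies of $M$. By Lemma~\ref{degree}, $M$ is trivial, and $(\lambda,\mu)$ is constant on $F'$.

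\emph{Step 3: $k=2$.} All derivatives of $\vartheta$ of order $k-1$ vanish on the image of $\sigma$. Differentiating along $F'$ and using Lemma~\ref{sections}(2), we get $\partial_u\psi=0$ for $u\in K_\phi$. Since $\partial_uQ_{v,\phi}=0$, equation \eqref{shape} gives $\partial_u\lambda=\partial_u\mu=0$. The spaces $K_\phi$ span $A$ by Lemma~\ref{coh}(3), so $\lambda$ and $\mu$ are constant polynomials. As $k\geq1$, we conclude that $\mu=0$, $k=2$ and $\lambda\in\CC^*$. The rank of $Q_{v,\phi}$ is $6$ by Lemma~\ref{quadrics}(1).
\end{proof}

\section{Theta divisors of quartic double solids}\label{sec:QDS}
Let $B\subset R_4$ be the open set of smooth quartics. For $f\in B$ let $Y_f=\{w^2=f\}$, with involution $\jmath\colon w\mapsto-w$. The ring $\Jac(f)$ is Gorenstein, with Hilbert function $(1,4,10,16,19,16,10,4,1)$. Residues identify $T_0^\vee J(Y_f)=H^{2,1}(Y_f)$ with $R_2$. Up to a nonzero constant, the derivative of the period map in the direction $\dot f\in R_4$ is the bilinear form
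\begin{equation}\label{IVHS}
R_2\times R_2\to\Jac(f)_8\cong\CC,\qquad(r_1,r_2)\mapsto\dot f\,r_1r_2;
\end{equation}
see \cite{CG80,Tu86}.

For a $1$-cycle $C$ of degree $6$ on $Y_f$, let $\AJ(C)$ be the Abel--Jacobi invariant of $C-3\ell$, where $\ell$ is the preimage of a line in $\PP^3$. Then $\AJ(\jmath C)=-\AJ(C)$.

\begin{thm}[Tikhomirov \cite{Tik86}; reproved in \cite{Cle91}]\label{Tik}
For general $f$, there is an irreducible family of smooth connected curves of degree $6$ and genus $3$ on $Y_f$ whose Abel--Jacobi image is dense in a translate of the theta divisor.
\end{thm}

We also use Welters' description of $d\AJ$ \cite[Lemma 2.8]{Wel81}. Let $T$ be the total space of $\oh_{\PP^3}(2)$, and let $C\subset Y=Y_f\subset T$ be a smooth curve. There is an exact sequence
\begin{equation}\label{Welters}
0\to N_{C/Y}(-2)\to N_{C/T}(-2)\to\oh_C(2)\to0 .
\end{equation}
The transpose of $d\AJ$ is the restriction $R_2\to H^0(\oh_C(2))$ followed by the connecting map to $H^1(N_{C/Y}(-2))=H^0(N_{C/Y})^\vee$.

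Call $C\subset T$ a \emph{Reye sextic} if it projects isomorphically onto a smooth connected sextic $\bar C\subset\PP^3$ of genus $3$ that lies on no quadric. The curves $\bar C$ have resolutions
\begin{equation}\label{HB}
0\to\oh(-4)^3\to\oh(-3)^4\to\mathcal I_{\bar C}\to0
\end{equation}
and form a smooth irreducible family \cite{Ell75}. The quartics containing such a curve are determinantal. They are dense in a hypersurface of $R_4$ whose general member is smooth; see \cite[\S6]{Bea00}. Since $R_2\cong H^0(\oh_C(2))$, there is a unique $q_C\in R_2$ with $w=q_C$ on $C$.

\begin{lem}\label{dAJ}
Let $f\in B$ and let $C\subset Y=Y_f$ be a Reye sextic with $q_C\neq0$. Then $H^1(N_{C/Y})=0$, and the image of $d\AJ$ is the hyperplane $q_C^\perp$.
\end{lem}

\begin{proof}
Computing $N_{\bar C/\PP^3}=\mathcal Ext^1(\mathcal I_{\bar C},\mathcal I_{\bar C})$ from \eqref{HB} gives the resolution
$$0\to\oh(-1)^{12}\to\oh^{24}\to\oh(1)^{12}\to N_{\bar C/\PP^3}\to0.$$
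So $N_{\bar C/\PP^3}(-2)$ is acyclic, and $H^0(N_{C/T}(-2))$ is spanned by $\partial/\partial w$. In \eqref{Welters} this section maps to $2q_C\ne0$. Hence $H^1(N_{C/Y})^\vee=H^0(N_{C/Y}(-2))=0$, and the connecting map has kernel $\CC q_C$.
\end{proof}

Let $\cH$ be the variety of tuples $(f,a,q,C)$, where $f\in R_4$, $a\in\CC^*$, $q\in R_2$, and $C$ is a Reye sextic on the surface
$$\{w^2=f,\ aw=q\}.$$
Thus $q_C=q/a$. Such a tuple amounts to $a$, $q$, the curve $\bar C$, and an arbitrary quartic $f-q_C^2$ containing $\bar C$. So $\cH$ is smooth and irreducible. Let $\overline\cH$ be the normalization of its closure in
$$R_4\times\big((\CC\oplus R_2)\setminus0\big)\times\operatorname{Hilb}(\PP(1,1,1,1,2)).$$
It contains $\cH$ as a dense open set. Modulo rescaling of $(a,q)$, it is proper over $R_4$. By normality, $\AJ$ is a holomorphic map from the part $\overline\cH_B$ over $B$ to the family of intermediate Jacobians.

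The key point is that the additive group $R_2$ acts. For $r\in R_2$, the automorphism $w\mapsto w+ar$ carries the surface of $(f,a,q)$ to the surface of
\begin{equation}\label{action}
(f+2qr+a^2r^2,\ a,\ q+a^2r).
\end{equation}
Moving $C$ by the same automorphism defines an action of $R_2$ on $\overline\cH$. It preserves $\cH$, and therefore preserves the boundary $\overline\cH\setminus\cH$.

\begin{lem}\label{onto}
There are a connected finite \'etale cover $\widetilde B\to B$, a family of symmetric theta divisors $\Theta_b$ over $\widetilde B$, and a lift $\overline\cH_B\to\widetilde B$, such that $\AJ(\overline\cH_b)=\Theta_b$ for every $b\in\widetilde B$.
\end{lem}

\begin{proof}
Let $f$ be very general. We first check that a general curve $C$ in Theorem~\ref{Tik} is a Reye sextic. If its projection lies on no quadric, then $w|_C$ comes from $R_2$, and we are done. Otherwise a quadric through the projection annihilates the image of $d\AJ$, so it is the value of the Gauss map of the theta divisor. The Gauss map is dominant, so for very general $C$ this quadric is very general. Its preimage in $Y_f$ is then a K3 surface of Picard number two, on which $C\sim\jmath C$. This gives $2\AJ(C)=0$, which is absurd.

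Since $\cH$ is irreducible, each component of a general fibre of $\cH\to B$ now dominates a translate of the theta divisor. We claim that each component is stable under the involution $\jmath\colon(f,a,q,C)\mapsto(f,a,-q,\jmath C)$. Let $B'\to R_4$ be the normalization of $R_4$ in the function field of $\cH$. Its general points parametrize these components. The involution acts on $B'$ and fixes pointwise the image of $\{q=0\}$, whose closure is a divisor lying over the determinantal quartics. If the action were nontrivial, $B'\to R_4$ would ramify along this divisor. Then $\cH\to R_4$ would fail to be smooth along a divisor through a general point of $\{q=0\}$. But over $B$ it is smooth outside $\{q=0\}$ by Lemma~\ref{dAJ}, and $\{q=0\}$ has codimension $10$. This proves the claim.

The translates are therefore symmetric. This gives a rational map from $\overline\cH_B$ to a component $\widetilde B$ of the finite \'etale cover of $B$ that parametrizes symmetric theta divisors. It is a morphism by normality. The image of $\AJ$ is irreducible, is closed by properness, and has general fibre $\Theta_b$. So it is the whole family of theta divisors.
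\end{proof}

As in Andreotti--Mayer \cite{AM67}, the heat equation constrains the tangent cone at a singular point that persists in a family. The action \eqref{action} supplies such families.

\begin{proof}[Proof of Theorem~\ref{QDS}]
Symmetric theta divisors differ by points of order two, so we may assume $\Theta=\Theta_b$ for some $b$ over $f$. Near $b$, the family is defined by a theta function $\vartheta(z,\tau)$ with characteristic. We write $d\vartheta\in R_2$ for its differential in $z$.

Let $p\in\overline\cH_b$ be any point with $\AJ(p)=z$, lying over $(f,a,q,C)$. Then $q\neq0$. Otherwise $C\subset\{w=0\}$, so that $\jmath C=C$ and $2z=0$.

\emph{Step 1: the singular point persists along the orbit of $p$.} By Lemma~\ref{dAJ}, the pullback of $d\vartheta$ under $\AJ$ is proportional to $q$ on a dense subset of $\overline\cH_B$. So near $p$ it equals $s\cdot q$ for a holomorphic function $s$, with $s(p)=0$.

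The function $s$ has no zero at a point $p'\in\cH$ near $p$. Indeed, by Lemma~\ref{dAJ} the theta divisor contains a smooth hypersurface germ through $\AJ(p')$. If $d\vartheta$ vanished there, the Hessian of $\vartheta$ would have rank at most $2$. But its rank is at least $3$ near $z$.

The zero set of $s$ is thus a hypersurface germ through $p$ contained in the boundary, so it is a union of local branches of the boundary. The vector fields of the $R_2$-action are tangent to the boundary, hence to each of its local branches. So for every $r\in R_2$ we have $s((tr)\cdot p)=0$ for small $t$.

\emph{Step 2: $q\bar h=0$.} Along the arc $(tr)\cdot p$, both $\vartheta$ and $d\vartheta$ vanish. Differentiating $\vartheta=0$ and applying the heat equation gives $\sum\dot\tau_{ij}\,\partial_i\partial_j\vartheta(z)=0$. By \eqref{action}, $\dot f=2qr$. By \eqref{IVHS}, this says $qr\bar h=0$ in $\Jac(f)_8$. As $r$ is arbitrary, $q\bar h=0$ in $\Jac(f)_6$.

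\emph{Step 3: the quadrics $q$ that occur.} Let $\xi\in R_2^\vee$ be a smooth point of the tangent cone. There is an arc in $\Theta$ through $z$ with tangent vector $\xi$, and along it $[d\vartheta]$ tends to $[h(\xi)]$. By Lemma~\ref{onto}, a sequence of points of the arc tending to $z$ lifts to $\overline\cH_b$. By properness we may assume that the lifts converge to a point $p$ over $z$. Its quadric $q$ is a nonzero multiple of $h(\xi)$, so $h(\xi)\bar h=0$ by Step~2. Such vectors $\xi$ span $R_2^\vee$, and the theorem follows.
\end{proof}

\section{Intermediate Jacobians of quartic double solids and Gushel--Mukai threefolds}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $J(X)\cong J(Y)$, where $Y=Y_f$, and fix a symmetric theta divisor. Theorem~\ref{GM} identifies $A^\vee$ with $R_2$. For $v\in V$ and $\phi\in V^\vee$, let
$$m_{v,\phi}\colon R_2\to\Jac(f)_6$$
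be multiplication by $\bar Q_{v,\phi}$. For general $(x,y)$, the point $\sigma(x,y)$ is a double point of rank $6$ and is not $2$-torsion. So Theorem~\ref{QDS} gives
$$m_{v,\phi}\circ Q_{v,\phi}=0\colon\ R_2^\vee\to\Jac(f)_6$$
on $\Sigma\times\Sigma'$. The entries of this matrix have bidegree $(2,2)$ in $(v,\phi)$. By Lemma~\ref{coh}(1), neither $\Sigma$ nor $\Sigma'$ lies on a quadric, so the identity holds on all of $V\times V^\vee$. There a general $Q_{v,\phi}$ is invertible, by Lemma~\ref{quadrics}(1). Hence $m_{v,\phi}=0$ for all $(v,\phi)$. Since $R_2\cdot R_2=R_4$, Gorenstein duality gives $\bar Q_{v,\phi}=0$. We obtain a surjection of graded algebras
\begin{equation}\label{surj}
\mathcal R_A:=\Sym(A^\vee)/(Q_{v,\phi}:v\in V,\ \phi\in V^\vee)\longrightarrow\bigoplus_{i=0}^4\Jac(f)_{2i}.
\end{equation}

On $\wedge^3V$, the forms $\xi\wedge v\wedge(\phi\con\xi)$ span the $35$ Pl\"ucker quadrics, which generate the ideal of $\Gr(3,V)$. The coordinate ring of $\Gr(3,V)$ is Gorenstein of dimension $10$, and $\omega_{\Gr(3,V)}=\oh(-6)$. Since $A$ has no decomposable vectors, the ten linear equations of $A$ form a regular sequence in this ring. Therefore $\mathcal R_A$ is Artinian Gorenstein, with socle in degree $4$, and
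$$\dim(\mathcal R_A)_2=175-10\cdot20+45=20 .$$
The map \eqref{surj} sends the socle onto $\Jac(f)_8\ne0$. Every nonzero ideal of $\mathcal R_A$ contains the socle, so \eqref{surj} is injective. This contradicts $\dim\Jac(f)_4=19$.
\end{proof}

\begin{lem}\label{indec}
For every smooth Gushel--Mukai threefold $X$, the principally polarized abelian variety $J(X)$ is indecomposable and is not the Jacobian of a curve.
\end{lem}

\begin{proof}
On a Jacobian, double points of the theta divisor have rank at most $4$ \cite{AM67}. So Theorem~\ref{GM} gives the second assertion. Suppose that $J(X)=J_1\times J_2$ and $\vartheta=\vartheta_1\vartheta_2$. At a double point of rank $6$ only one factor vanishes. For general $(x,y)$ it is always the same factor, say $\vartheta_1$. Then $T_0J_2\subset\ker Q_{v,\phi}$ on $\Sigma\times\Sigma'$, hence for all $(v,\phi)$ by bilinearity. By Lemma~\ref{quadrics}(1), $J_2=0$.
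\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
By \cite{CG72}, a principally polarized abelian variety factors uniquely into indecomposable ones, and the factors of an intermediate Jacobian that are not Jacobians of curves are birational invariants. If $X$ and $Y$ were birational, $J(X)$ would be a factor of $J(Y)$ by Lemma~\ref{indec}. Both have dimension $10$, so this contradicts Theorem~\ref{main}.

A fully faithful functor of Fourier--Mukai type induces a morphism of Hodge structures on $\mathrm K_1^{\mathrm{top}}$ that preserves the Euler form. For the categories in (2), these data give the polarized intermediate Jacobians \cite[\S5]{Per22}. An embedding $\Ku(X)\to D^b(Y')$ would thus make $J(X)$ a factor of $J(Y')$, hence of $J(Y)$, which is impossible. An embedding $\Ku(Y)\to D^b(X')$ would make $J(Y)$ a factor of $J(X')$. Then $J(Y)$ would be either $J(X)$ or a product of Jacobians of curves. The first case contradicts Theorem~\ref{main}. Voisin \cite{Voi88} excluded the second for every smooth $Y$.
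\end{proof}

\begin{rem}
By the Clemens--Griffiths criterion, Lemma~\ref{indec} also shows that every smooth Gushel--Mukai threefold is irrational. The polarization is used throughout, and we make no claim about isogenies between $J(X)$ and $J(Y)$. We also neither use nor prove the uniqueness part of \cite[Conjecture 8.1]{DIM11}.
\end{rem}

\begin{thebibliography}{JLLZ22}

\bibitem[AM67]{AM67} A. Andreotti and A. Mayer. On period relations for abelian integrals on algebraic curves. \emph{Ann. Scuola Norm. Sup. Pisa}, 21:189--238, 1967.

\bibitem[Bea00]{Bea00} A. Beauville. Determinantal hypersurfaces. \emph{Michigan Math. J.}, 48:39--64, 2000.

\bibitem[BP23]{BP23} A. Bayer and A. Perry. Kuznetsov's Fano threefold conjecture via K3 categories and enhanced group actions. \emph{J. Reine Angew. Math.}, 800:107--153, 2023.

\bibitem[CG72]{CG72} H. Clemens and P. Griffiths. The intermediate Jacobian of the cubic threefold. \emph{Ann. of Math.}, 95:281--356, 1972.

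\bibitem[CG80]{CG80} J. Carlson and P. Griffiths. Infinitesimal variations of Hodge structure and the global Torelli problem. In \emph{Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers}, pages 51--76, 1980.

\bibitem[Cle91]{Cle91} H. Clemens. The quartic double solid revisited. \emph{Proc. Sympos. Pure Math.}, 53:89--101, 1991.

\bibitem[Deb90]{Deb90} O. Debarre. Sur le th\'eor\`eme de Torelli pour les solides doubles quartiques. \emph{Compositio Math.}, 73:161--187, 1990.

\bibitem[DIM11]{DIM11} O. Debarre, A. Iliev, and L. Manivel. On nodal prime Fano threefolds of degree 10. \emph{Sci. China Math.}, 54:1591--1609, 2011.

\bibitem[DIM12]{DIM12} O. Debarre, A. Iliev, and L. Manivel. On the period map for prime Fano threefolds of degree 10. \emph{J. Algebraic Geom.}, 21:21--59, 2012.

\bibitem[DK18]{DK18} O. Debarre and A. Kuznetsov. Gushel--Mukai varieties: classification and birationalities. \emph{Algebr. Geom.}, 5:15--76, 2018.

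\bibitem[DK19]{DK19} O. Debarre and A. Kuznetsov. Gushel--Mukai varieties: linear spaces and periods. \emph{Kyoto J. Math.}, 59:897--953, 2019.

\bibitem[DK20]{DK20} O. Debarre and A. Kuznetsov. Gushel--Mukai varieties: intermediate Jacobians. \emph{\'Epijournal G\'eom. Alg\'ebrique}, 4, Article 19, 2020.

\bibitem[Ell75]{Ell75} G. Ellingsrud. Sur le sch\'ema de Hilbert des vari\'et\'es de codimension 2 dans $\PP^e$ \`a c\^one de Cohen--Macaulay. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 8:423--431, 1975.

\bibitem[JLLZ22]{JLLZ22} A. Jacovskis, X. Lin, Z. Liu, and S. Zhang. Infinitesimal categorical Torelli theorems for Fano threefolds. arXiv:2203.08187, 2022.

\bibitem[J\'oz78]{Joz78} T. J\'ozefiak. Ideals generated by minors of a symmetric matrix. \emph{Comment. Math. Helv.}, 53:595--607, 1978.

\bibitem[KS23]{KS23} A. Kuznetsov and E. Shinder. Derived categories of Fano threefolds and degenerations. arXiv:2305.17213, 2023.

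\bibitem[Kuz09]{Kuz09} A. Kuznetsov. Derived categories of Fano threefolds. \emph{Proc. Steklov Inst. Math.}, 264:110--122, 2009.

\bibitem[LZ23]{LZ23} X. Lin and S. Zhang. Kuznetsov's Fano threefold conjecture via Hochschild--Serre algebra. arXiv preprint, November 2023.

\bibitem[Mum74]{Mum74} D. Mumford. Prym varieties I. In \emph{Contributions to Analysis}, pages 325--350. Academic Press, 1974.

\bibitem[Per22]{Per22} A. Perry. The integral Hodge conjecture for two-dimensional Calabi--Yau categories. \emph{Compositio Math.}, 158:287--333, 2022.

\bibitem[Tik86]{Tik86} A. S. Tikhomirov. The Abel--Jacobi map of sextics of genus three on double spaces of $\PP^3$ of index two. \emph{Soviet Math. Dokl.}, 33:204--206, 1986.

\bibitem[Tu86]{Tu86} L. Tu. Macaulay's theorem and local Torelli for weighted hypersurfaces. \emph{Compositio Math.}, 60:33--44, 1986.

\bibitem[Tyu80]{Tyu80} A. N. Tyurin. The middle Jacobian of three-dimensional varieties. \emph{J. Soviet Math.}, 13:707--745, 1980.

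\bibitem[Voi88]{Voi88} C. Voisin. Sur la jacobienne interm\'ediaire du double solide d'indice deux. \emph{Duke Math. J.}, 57:629--646, 1988.

\bibitem[Wel81]{Wel81} G. E. Welters. \emph{Abel--Jacobi isogenies for certain types of Fano threefolds}. Mathematical Centre Tracts 141, Amsterdam, 1981.

\bibitem[Zha20]{Zha20} S. Zhang. Bridgeland moduli spaces for Gushel--Mukai threefolds and Kuznetsov's Fano threefold conjecture. arXiv:2012.12193, 2020.

\end{thebibliography}

\end{document}
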